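\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathscr C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\les}{\lesssim}

\title[Vacuum boundaries for Riesz flows]{Smooth vacuum boundaries for the Euler--Riesz system\\ and the fractional porous medium equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

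\begin{document}

\begin{abstract}
We prove local well-posedness in $C^\infty$ of the vacuum free boundary problem for the pressureless Euler--Riesz system with potential $(-\Delta)^{-s}\rho$, for all $0<s<1$ and all dimensions $n\ge2$. The density vanishes like the power $1-s$ of the distance to the boundary, and its support is diffeomorphic to a ball. For the fractional porous medium equation with such data, we show that the weak solution is unique and has a $C^\infty$ free boundary for a short time. This holds for all time if the data are close to a Barenblatt profile. The proofs use a weighted framework, dictated by the degenerate factor of the density, together with Hardy inequalities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $n\ge2$ and $0<s<1$, and let $g(x)=c_{n,s}|x|^{2s-n}$ be the kernel of $(-\Delta)^{-s}$ on $\R^n$. A cloud of particles that repel each other through $g$ obeys the pressureless Euler--Riesz system
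\begin{align}
\rho(\partial_tu+u\cdot\nabla u)+\rho\nabla g*\rho&=0\quad\text{in }\Omega(t),\label{ER1}\\
\partial_t\rho+\dive(\rho u)&=0\quad\text{in }\Omega(t).\label{ER2}
\end{align}
The density $\rho$ is positive in the bounded domain $\Omega(t)$ and zero outside, and $\partial\Omega(t)$ moves with the velocity $u$. If \eqref{ER1} is replaced by Darcy's law $u=-\nabla g*\rho$, we obtain the fractional porous medium equation
\begin{equation}\label{PM}
\partial_t\rho=\dive\big(\rho\nabla(-\Delta)^{-s}\rho\big).
\end{equation}
We consider densities with
\begin{equation}\label{PV}
\rho\simeq\dist(x,\partial\Omega(t))^{1-s}.
\end{equation}
This is the behavior of the self-similar solutions of \eqref{PM}. For $s=0$, the system \eqref{ER1}--\eqref{ER2} is the isentropic Euler system with $\gamma=2$, and \eqref{PV} is the physical vacuum condition for a gas. For $s=1$, the density in \eqref{PV} jumps at the boundary, as it does for a liquid.

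For a local pressure law the free boundary problem is well understood. We refer to \cite{CLS,CS,JM,IT} for a gas and to \cite{Lin,Li,LZ} for a liquid. The system \eqref{ER1}--\eqref{ER2} is the mean-field limit of Newton's equations with Riesz forces \cite{Se}. Classical solutions of Euler--Riesz systems were constructed in \cite{CJ1,DD}, for densities which are positive or are smooth across the vacuum. A vacuum free boundary problem for a viscous model was studied in \cite{CDWZ}. These results do not cover \eqref{ER1}--\eqref{ER2} under \eqref{PV}.

Caffarelli and V\'azquez \cite{CV1} constructed weak solutions of \eqref{PM} and proved finite speed of propagation; see also \cite{LMS}. Bounded weak solutions are H\"older continuous \cite{CSV}. The Barenblatt solutions were found in \cite{BIK,CV2}, convergence to them was proved in \cite{CV2}, and rates were obtained in one dimension in \cite{CHSV}. Solutions which are smooth across the vacuum exist for a short time \cite{CJ2}. In several dimensions, the regularity of the free boundary and the uniqueness of weak solutions are long-standing questions; see the survey \cite{V}. When $s=0$, the free boundary is smooth for a short time by Daskalopoulos and Hamilton \cite{DH}, and for large time by Koch \cite{K}. For $0<s<1$ and $n\geq2$, we know of no earlier construction, apart from explicit solutions, of solutions of either model that satisfy \eqref{PV} and have a smooth moving boundary.

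Here we construct such solutions for both models and for every $0<s<1$. For \eqref{ER1}--\eqref{ER2} we need no assumption on the vorticity or on the sign of the acceleration. For \eqref{PM} we also prove weak-strong uniqueness, so that our results are regularity theorems for weak solutions, and we prove the global stability of the Barenblatt solution in $C^\infty$ up to the free boundary. The data are smooth and the support is diffeomorphic to a ball. Our method loses derivatives, so it does not give well-posedness in a fixed Sobolev space. We make no claim about weak solutions with general data.

Our weighted framework resembles the approach of Li \cite{Li} to a compressible liquid. There the initial density is split into a part which vanishes like the distance function and a part which is bounded below. The first part produces a weighted energy, and the Hardy inequality converts that energy into an unweighted fractional Sobolev norm. In our setting the density is a product. On the unit ball the density is $w^{1-s}m$, where $w=1-|x|^2$ and $m$ is bounded below. The factor $w^{1-s}$ is the same for all data and determines the weighted spaces, while $m$ is only a coefficient. The potential energy of a perturbation is an unweighted $H^{-s}$ norm, and two Hardy inequalities connect it with the weighted norms. One closes the commutator estimates. The other, which is the one used in \cite{Li}, gives the spectral gap behind the global result.

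The main difficulty is normal regularity. In the local theory one solves the equation for the normal derivative, and this is not possible for a nonlocal force. Instead, we commute the equation with an operator $\Lambda$ which counts the degree of orthogonal polynomials on the ball. It controls all derivatives, and it commutes exactly with the gradient, with the weighted divergence, and with every Riesz potential whose kernel is even and homogeneous. The last property holds because these potentials preserve polynomials. For the isotropic kernel this is known \cite{DKK}, and it goes back to Galin's theorem in contact mechanics; the smoothness of the potential up to the boundary also follows from the transmission theory in \cite{G}. What we add is the use of this fact as a commutation principle for the linearization at an arbitrary flow map.

Section~\ref{s2} contains the Lagrangian formulation and the main results. The weighted spaces are introduced in Section~\ref{s3}, and the Riesz potential is estimated in Section~\ref{s4}. Section~\ref{s5} is devoted to the linear energy estimates. We prove local existence in Section~\ref{s6}, global existence in Section~\ref{s7}, and weak-strong uniqueness in Section~\ref{s8}. The auxiliary results that we quote are stated in Appendix~\ref{sA}.

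\section{Lagrangian formulation and the main results}\label{s2}
\subsection{The reference domain and the initial density}
Let $B$ be the open unit ball, and put
\[
w(x)=1-|x|^2,\qquad a=1-s,\qquad \CC=C^\infty(\bar B).
\]
Elements of $\CC$ may be scalar, vector, or matrix valued. We call $\rho_0$ \emph{admissible} if it is a push-forward
\begin{equation}\label{adm}
\rho_0=(\eta_0)_\#(m\,w^a\,dx),
\end{equation}
where $\eta_0\colon\bar B\to\R^n$ is a smooth embedding and $m\in\CC$ is positive on $\bar B$. Equivalently, the support $\bar\Omega$ of $\rho_0$ is diffeomorphic to $\bar B$, and $\rho_0^{1/a}\in C^\infty(\bar\Omega)$ is positive in $\Omega$ and vanishes on $\partial\Omega$ with nonzero gradient.

\subsection{Lagrangian formulation}
For an embedding $\eta\in\CC$, we write $A=(D\eta)^{-1}$ and
\[
I_\eta f(x)=\int_Bg(\eta(x)-\eta(y))f(y)\,w(y)^{-s}\,dy .
\]
If $\rho=\eta_\#(mw^a)$, then $(g*\rho)\circ\eta=I_\eta(wm)$. Thus the force is
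\begin{equation}\label{force}
\cN(\eta)=-(\nabla g*\rho)\circ\eta=-A^T\nabla I_\eta(wm).
\end{equation}
The system \eqref{ER1}--\eqref{ER2} becomes
\begin{equation}\label{L2}
\eta_{tt}=\cN(\eta),\qquad \eta(0)=\eta_0,\qquad \eta_t(0)=v_0:=u_0\circ\eta_0,
\end{equation}
while \eqref{PM} becomes
\begin{equation}\label{L1}
\eta_t=\cN(\eta),\qquad \eta(0)=\eta_0 .
\end{equation}
A \emph{smooth solution} is a solution $\eta\in C^\infty([0,T]\times\bar B)$ such that every $\eta(t)$ is an embedding. The density $\rho(t)=\eta(t)_\#(mw^a)$ is then admissible for all $t$, the free boundary $\eta(t,\partial B)$ is smooth in space and time, and $u=\eta_t\circ\eta^{-1}$ is smooth up to the free boundary.

\subsection{Weak and self-similar solutions}
Let $E(\sigma)=\frac12\int\sigma\,g*\sigma$. A \emph{weak solution} of \eqref{PM} on $[0,T]$ is a nonnegative $\sigma\in L^\infty(0,T;L^1\cap L^\infty(\R^n))$, weakly continuous in time, such that $\nabla g*\sigma\in L^2_{\rm loc}([0,T]\times\R^n)$, the equation holds in distributions, and
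\begin{equation}\label{EI}
E(\sigma(t))+\int_0^t\!\!\int\sigma|\nabla g*\sigma|^2\le E(\sigma(0))\quad\text{for a.e. }t .
\end{equation}
Solutions of this kind are constructed in \cite{CV1}.

There is a constant $m_*>0$ such that $\cN(\id)=\id$ when $m=m_*$; see Section~\ref{s7}. We set
\[
\rho_*=m_*w_+^a,\qquad \ell(t)=\big(1+(n+2-2s)t\big)^{1/(n+2-2s)} .
\]
The Barenblatt solution is $(\ell(t)\,\id)_\#\rho_*$.

\subsection{Main results}
Throughout, $n\ge2$ and $0<s<1$.

\begin{Theorem}\label{T1}
Let $\rho_0$ be admissible and $v_0\in\CC$. Then \eqref{L2} has a unique smooth solution on some interval $[0,T]$. The same $T$ serves for all $(\eta_0,v_0,m)$ in a neighborhood of the given data in $\CC$, and the solution depends smoothly on these data.
\end{Theorem}

\begin{Theorem}\label{T2}
Let $\rho_0$ be admissible.
\begin{enumerate}
\item[(i)] The conclusions of Theorem~\ref{T1} hold for \eqref{L1}.
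\item[(ii)] On any interval $[0,T]$ where \eqref{L1} has a smooth solution, its density is the only weak solution of \eqref{PM} with initial value $\rho_0$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{T3}
There exist $\nu,\epsilon_1>0$ and $r_1\in\mathbb N$, depending only on $n$ and $s$, with the following property. Let $\rho_0$ be given by \eqref{adm}, with $\int\rho_0=\int\rho_*$ and
\[
\|\eta_0-\id\|_{C^{r_1}(\bar B)}+\|m-m_*\|_{C^{r_1}(\bar B)}\le\epsilon_1 .
\]
Then the smooth solution of \eqref{L1} is global. Its density is $\rho(t)=(\ell(t)\Psi(t))_\#\rho_*$, where the embeddings $\Psi(t)$ satisfy
\[
\|\Psi(t)-\id\|_{C^k(\bar B)}\le C_k\,\ell(t)^{-\nu},\qquad t\ge0,\quad k\in\mathbb N .
\]
\end{Theorem}

The condition on the mass is a normalization, since multiplying $\rho$ by a constant only rescales time. Below, $c$ denotes a loss of derivatives. It may change from line to line, but it never depends on the order $k$ or $r$ of the estimate. The constants in $\les$ may depend on that order.

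\section{The weighted functional framework}\label{s3}
\subsection{Orthogonal polynomials}
Let $\cP_N$ be the space of polynomials of degree at most $N$. For $\mu>-1$, let $V_N^\mu$ be the orthogonal complement of $\cP_{N-1}$ in $\cP_N$, taken in $L^2_\mu=L^2(B,w^\mu dx)$. The operator
\[
L_\mu f=-w^{-\mu}\dive\big(w^\mu(\nabla f-(x\cdot\nabla f)x)\big)
=-\Delta f+(x\cdot\nabla)^2f+(n+2\mu)\,x\cdot\nabla f
\]
is symmetric in $L^2_\mu$ and preserves each $\cP_N$. Hence it equals $N(N+n+2\mu)$ on $V_N^\mu$. Also,
\begin{equation}\label{form}
\int_Bw^\mu fL_\mu f=\int_Bw^\mu\big(|\nabla f|^2-|x\cdot\nabla f|^2\big)\ge\int_Bw^{\mu+1}|\nabla f|^2 .
\end{equation}

We measure scalars in $Y=L^2_{-s}$, with inner product $(\cdot,\cdot)$, and vector fields in $\cH=(L^2_a)^n$, with inner product $\langle\cdot,\cdot\rangle$. These spaces are the orthogonal sums of the \emph{levels}
\[
Y_N=V_N^{-s},\qquad \cH_N=(V_{N-1}^a)^n,\qquad N\geq0,
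\]
where $\cH_0=\{0\}$. In both spaces $\pi_N$ is the projection on level $N$, and
\[
\Lambda=\sum_N(N+1)\pi_N,\qquad \|W\|_k=\|\Lambda^kW\|_{\cH}.
\]
The weighted divergence
\[
\delta W=-w^s\dive(w^aW)=-w\dive W+2a\,x\cdot W
\]
satisfies $\langle\nabla f,W\rangle=(f,\delta W)$.

\begin{Lemma}\label{Lcx}
We have $\nabla Y_N\subset\cH_N$ and $\delta\cH_N\subset Y_N$. Thus $\Lambda$ commutes with $\nabla$ and $\delta$. Moreover,
\begin{equation}\label{grad}
\|\nabla f\|_0\les\|\Lambda f\|_Y,\qquad\|\delta W\|_Y\les\|W\|_1 .
\end{equation}
\end{Lemma}
\begin{proof}
The operator $\nabla$ lowers the degree by one, and its adjoint $\delta$ raises it by at most one. This gives the two inclusions. The first bound follows from \eqref{form} with $\mu=-s$, and the second follows by duality on each level.
\end{proof}

Let $\PP$ be the orthogonal projection in $\cH$ on the complement of the gradients of polynomials. By Lemma~\ref{Lcx}, it preserves the levels, and $\delta\PP=0$.

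\subsection{The grading}
A function $f$ on $\bar B$ lifts to the function $(x,x_{n+1})\mapsto f(x)$ on $S^n$, which is even in $x_{n+1}$. We denote by $|f|_r$ the $C^r(S^n)$ norm of the lift.

\begin{Lemma}\label{Lgr}
The gradings $|f|_r$, $\|\Lambda^rf\|_Y$, and $\|f\|_r$ are tamely equivalent, and each defines the usual topology of $\CC$. For every $l$ there is $c=c(l)$ such that
\begin{equation}\label{app}
\dist_{C^l(\bar B)}(f,\cP_N)\les(N+1)^{-r}|f|_{r+c}.
\end{equation}
A linear map which is bounded from some $C^l(\bar B)$ to $L^\infty$ and does not raise the degree of polynomials is tame. In particular, $\nabla$ is tame.
\end{Lemma}
\begin{proof}
Markov's inequality $\|\nabla p\|_{L^\infty(B)}\le N^2\|p\|_{L^\infty(B)}$ for $p\in\cP_N$ implies $\|p\|_{C^l(\bar B)}\les(N+1)^{c+2l}\|p\|_{L^2_\mu}$. Hence, if $f=\sum f_N$ with $f_N\in V_N^\mu$, then
\[
\|f_N\|_{L^2_\mu}\les\dist_{L^\infty}(f,\cP_{N-1}),\qquad
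\dist_{C^l}(f,\cP_N)\les\sum_{j>N}j^{c+2l}\|f_j\|_{L^2_\mu}.
\]
Therefore the gradings $(\sum(N+1)^{2r}\|f_N\|^2_{L^2_\mu})^{1/2}$ are tamely equivalent for all $\mu>-1$. For $\mu=-1/2$ they are the Sobolev norms of the lift, because $V_N^{-1/2}$ lifts to the even spherical harmonics of degree $N$. This proves the equivalence and \eqref{app}. For the last statement, apply the map to each $f_N$ and use Bernstein's inequality $|p|_r\les(N+1)^r\|p\|_{L^\infty}$.
\end{proof}

Thus $\CC$ is the space of even functions in $C^\infty(S^n)$, with its usual grading. Products, and compositions with fixed smooth functions, are smooth tame maps by the Moser inequalities. In the same way we grade functions on $\bar B\times\bar B\times S^{n-1}$ by their lifts to $S^n\times S^n\times S^{n-1}$. The same proof gives \eqref{app} for them, with approximants that are polynomials in the first two variables.

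\subsection{Commutator estimates}
Let $S$ be an operator between two inner product spaces in which the levels are orthogonal. We say that $S$ has \emph{bandwidth} $N_0$ if $\pi_{N+j}S\pi_N=0$ for $|j|>N_0$, and we set
\[
\|S\|_{(r)}=\sum_{j\in\mathbb Z}(1+|j|)^r\sup_N\|\pi_{N+j}S\pi_N\| .
\]
These norms are submultiplicative. The $j$-th supremum is at most $\|S-S'\|$ whenever $S'$ has bandwidth less than $|j|$. Multiplication by a polynomial of degree $N_0$ has bandwidth $N_0$, since both it and its adjoint raise the degree by at most $N_0$. By \eqref{app}, multiplication by a matrix $p\in\CC$ on $\cH$ therefore satisfies
\begin{equation}\label{mult}
\|p\|_{(r)}\les|p|_{r+c}.
\end{equation}

\begin{Lemma}\label{Lcom}
For every integer $k\ge1$,
\begin{align*}
\|\Lambda^kSf\|&\les\|S\|_{(0)}\|\Lambda^kf\|+\|S\|_{(k)}\|f\|,\\
\|[\Lambda^k,S]f\|&\les\|S\|_{(1)}\|\Lambda^{k-1}f\|+\|S\|_{(k)}\|f\|,\\
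\|\Lambda[\Lambda^k,S]f\|&\les\|S\|_{(1)}\|\Lambda^{k}f\|+\|S\|_{(k+1)}\|f\| .
\end{align*}
\end{Lemma}
\begin{proof}
Write $S=\sum_jS_j$, where $S_j=\sum_N\pi_{N+j}S\pi_N$. For each $j$, the images of different levels under $S_j$ are orthogonal. With $p=N+1$ and $q=p+j\ge1$, we have
\[
q^k\les p^k+|j|^k,\qquad|q^k-p^k|\les|j|p^{k-1}+|j|^k,\qquad q|q^k-p^k|\les|j|p^k+|j|^{k+1}.
\]
It remains to sum in $j$.
\end{proof}

\section{Estimates of the Riesz potential}\label{s4}
A \emph{kernel} is a function $\kappa\in C^\infty(\bar B\times\bar B\times S^{n-1})$ which is even in the last variable. We put
\[
I[\kappa]f(x)=\int_B\kappa\Big(x,y,\frac{x-y}{|x-y|}\Big)\frac{f(y)\,w(y)^{-s}}{|x-y|^{n-2s}}\,dy .
\]
The integral converges uniformly in $x$. Indeed, for a bounded smooth domain $\Omega$, a dyadic decomposition gives
\begin{equation}\label{unif}
\int_{\Omega\cap\{|x-y|<\epsilon\}}|x-y|^{2s-n}\dist(y,\partial\Omega)^{-s}\,dy\les\epsilon^s,\qquad x\in\R^n .
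\end{equation}

\begin{Lemma}\label{Lpoly}
If $\kappa=\kappa(\theta)$ depends only on the last variable, then $I[\kappa]Y_N\subset Y_N$. If $\kappa$ is a polynomial of degree at most $N_0$ in each of $x$ and $y$, then $I[\kappa]$ has bandwidth $2N_0$.
\end{Lemma}
\begin{proof}
Let $\kappa=\kappa(\theta)$, $f\in\cP_N$, and $x\in B$. We use polar coordinates centered at $x$, the evenness of $\kappa$, and Taylor's formula to get
\[
I[\kappa]f(x)=\frac12\sum_{j=0}^N\int_{S^{n-1}}\kappa(\theta)\frac{(\theta\cdot\nabla)^jf(x)}{j!}\,J_j(x,\theta)\,d\theta,
\qquad J_j=\int_{r_-}^{r_+}\frac{r^j|r|^{2s-1}}{w(x+r\theta)^{s}}\,dr .
\]
Here $r_-<0<r_+$ are the roots of $w(x+r\theta)=w(x)-2r\,x\cdot\theta-r^2$. With principal branches, the function
\[
\Phi(z)=z^{j-1}(1-r_+/z)^{-s}(1-r_-/z)^{-s}
\]
is holomorphic outside $[r_-,r_+]$, and its singularities at $0$ and $r_\pm$ are integrable. On both $(r_-,0)$ and $(0,r_+)$,
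\[
\Phi(r-i0)-\Phi(r+i0)=2i\sin(\pi s)\,r^j|r|^{2s-1}w(x+r\theta)^{-s}.
\]
We integrate $\Phi$ over a large circle and collapse the circle on $[r_-,r_+]$. This shows that $\pi^{-1}\sin(\pi s)J_j$ is the coefficient of $\zeta^j$ in
\[
\big(1+2(x\cdot\theta)\zeta-w(x)\zeta^2\big)^{-s}.
\]
That coefficient is a polynomial in $x$ of degree at most $j$. Hence $I[\kappa]\cP_N\subset\cP_N$. As $I[\kappa]$ is symmetric in $Y$, it preserves $Y_N$. In the second statement, $I[\kappa]$ is a finite sum of operators $x^\alpha I[\kappa_{\alpha\beta}(\theta)]x^\beta$ with $|\alpha|,|\beta|\le N_0$.
\end{proof}

We define the potential energy norm by
\[
\|f\|_X^2=(I_{\id}f,f)=\|1_Bw^{-s}f\|^2_{\dot H^{-s}(\R^n)} .
\]
By Lemma~\ref{Lpoly}, the levels $Y_N$ are also orthogonal in $X$. The next lemma relates this unweighted norm to the weighted ones.

\begin{Lemma}\label{Lhardy}
Let $f,p,W\in\CC$. For each embedding $\eta$ we have $(I_\eta f,f)\simeq\|f\|_X^2$. Moreover, $\|pf\|_X\les\|p\|_{C^1}\|f\|_X$ and
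\begin{align}
\|f\|_X&\les\|f\|_Y,\label{H1}\\
\|f\|_Y\les\|f\|_{H^s(B)}&\les\|\nabla f\|_0\quad\text{if }(f,1)=0,\label{H2}\\
\|(1-\PP)W\|_0&\les\|\delta W\|_X.\label{gap}
\end{align}
\end{Lemma}
\begin{proof}
The quantity $(I_\eta f,f)^{1/2}$ is the $\dot H^{-s}$ norm of $\eta_\#(w^{-s}f)$. Since $2s<n$, the restriction from $\dot H^s(\R^n)$ to $H^s(\eta(B))$ is bounded, and it has a bounded right inverse. Composition with $\eta$ is an isomorphism from $H^s(\eta(B))$ to $H^s(B)$. By duality,
\begin{equation}\label{dual}
(I_\eta f,f)^{1/2}\simeq\sup\{(f,\phi):\phi\in\CC,\ \|\phi\|_{H^s(B)}\le1\}.
\end{equation}
This gives the first two assertions. The Hardy inequality \eqref{A1} gives $\|\phi\|_Y\les\|\phi\|_{H^s(B)}$, and hence \eqref{H1}.

Next, the Hardy inequality \eqref{A2} bounds $\|f\|_{H^{(1+s)/2}}$ by $\|\nabla f\|_0+\|f\|_{L^2}$. Since $(1+s)/2>s$, the embedding of $H^{(1+s)/2}(B)$ in $H^s(B)$ is compact. If \eqref{H2} failed, we would obtain in the limit a nonzero constant $f$ with $(f,1)=0$, which is absurd. Finally, for a polynomial $\phi$ with $(\phi,1)=0$, we infer from \eqref{dual} and \eqref{H2} that
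\[
\langle W,\nabla\phi\rangle=(\delta W,\phi)\les\|\delta W\|_X\|\nabla\phi\|_0 .
\]
This is \eqref{gap}.
\end{proof}

\begin{Lemma}\label{Lker}
Every kernel satisfies
\begin{equation}\label{bil}
|(I[\kappa]f,h)|\les\|\kappa\|_{C^{2n+5}}\|f\|_X\|h\|_X .
\end{equation}
Regarded as an operator from $X$ to $Y$, it satisfies
\begin{equation}\label{band}
\|I[\kappa]\|_{(r)}\les|\kappa|_{r+c}.
\end{equation}
In particular, $(\kappa,f)\mapsto I[\kappa]f$ is a tame bilinear map with values in $\CC$.
\end{Lemma}
\begin{proof}
First let $\kappa=\kappa(\theta)$. The Fourier transform of $K(x)=\kappa(x/|x|)|x|^{2s-n}$ is homogeneous of degree $-2s$. On the unit sphere it is bounded by $C\|\kappa\|_{C^2}$, because $K$ is integrable near $0$ and $D^2K$ is integrable near infinity. Plancherel's theorem gives \eqref{bil} with $\|\kappa\|_{C^2}$ on the right.

In general, we extend $\kappa$ periodically in $(x,y)$ and expand it as $\sum e^{i\alpha\cdot x+i\beta\cdot y}\kappa_{\alpha\beta}(\theta)$. Then
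\[
\sum_{\alpha,\beta}(1+|\alpha|)(1+|\beta|)\|\kappa_{\alpha\beta}\|_{C^2}\les\|\kappa\|_{C^{2n+5}},
\]
and \eqref{bil} follows from the product bound in Lemma~\ref{Lhardy}.

By \eqref{bil} and \eqref{H1}, the norm of $I[\kappa]\colon X\to Y$ is at most $C\|\kappa\|_{C^{2n+5}}$. We apply this to $\kappa-\kappa'$, where $\kappa'$ is a polynomial approximant of degree less than $|j|/2$. Lemma~\ref{Lpoly} and \eqref{app} then give \eqref{band}. The last statement follows from \eqref{band}, \eqref{H1}, and Lemmas~\ref{Lgr} and~\ref{Lcom}.
\end{proof}

\begin{Lemma}\label{LN}
Every embedding $\eta_0$ has a neighborhood $\cU=\{|\eta-\eta_0|_{r_0}<\epsilon_0\}$ consisting of embeddings, on which the following hold.
\begin{enumerate}
\item[(i)] $I_\eta=I[\kappa_\eta]$, where $\eta\mapsto\kappa_\eta$ is smooth tame, and $(I_\eta f,f)\simeq\|f\|_X^2$ uniformly in $\eta$.
\item[(ii)] The force $\cN$ is a smooth tame function of $(\eta,m)$ with values in $\CC$. Its derivative in $\eta$ is
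\begin{equation}\label{lin}
\cN'(\eta)\xi=A^T(D\cN(\eta))^T\xi-A^T\nabla I_\eta\delta(mA\xi).
\end{equation}
\end{enumerate}
\end{Lemma}
\begin{proof}
We have $\eta(x)-\eta(y)=F(x,y)(x-y)$, where
\[
F(x,y)=\int_0^1D\eta(y+\tau(x-y))\,d\tau .
\]
The linear map $\eta\mapsto F$ does not raise degrees, so it is tame by Lemma~\ref{Lgr}. Take $r_0$ large and $\epsilon_0$ small. Let $\chi$ be a cutoff which equals $1$ near $0$, with support so small that $F(x,y)$ is uniformly invertible for $x-y\in\operatorname{supp}\chi$ and $\eta\in\cU$. Then $I_\eta=I[\kappa_\eta]$ with
\[
\kappa_\eta=\chi(x-y)\,g(F(x,y)\theta)+(1-\chi(x-y))\,|x-y|^{n-2s}g(\eta(x)-\eta(y)).
\]
This is even in $\theta$, and it is a fixed smooth function of $x,y,\theta,F,\eta(x),\eta(y)$. Hence $\eta\mapsto\kappa_\eta$ is smooth tame. Coercivity holds at $\eta_0$ by Lemma~\ref{Lhardy}, and it persists on $\cU$ by \eqref{bil}. The smooth tameness of $\cN$ follows from \eqref{force} and Lemma~\ref{Lker}.

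To compute the derivative, put $P=I_\eta(wm)$, $\rho=\eta_\#(mw^a)$, and $\tilde\xi=\xi\circ\eta^{-1}$. The variation of $P$ at $x$, with $\mathbf x=\eta(x)$, is
\[
\int\nabla g(\mathbf x-\mathbf y)\cdot(\tilde\xi(\mathbf x)-\tilde\xi(\mathbf y))\rho(\mathbf y)\,d\mathbf y
=\tilde\xi(\mathbf x)\cdot(g*\nabla\rho)(\mathbf x)-g*\dive(\rho\tilde\xi)(\mathbf x).
\]
There is no boundary term, since $\rho$ vanishes on the boundary and $|\nabla\rho|\les\dist^{-s}$. Changing variables, we find
\begin{equation}\label{varP}
P'\xi=-\xi\cdot\cN(\eta)+I_\eta\delta(mA\xi).
\end{equation}
We now differentiate $(D\eta)^T\cN=-\nabla P$ in the direction $\xi$. The two terms $(D\xi)^T\cN$ cancel, and \eqref{lin} follows.
\end{proof}

\section{Energy estimates}\label{s5}
Let $\eta\in C^1([0,T];\CC)$ take values in $\cU$, and let $z\in C([0,T];\CC)$ satisfy $\delta z=0$. We set
\[
G=m^{-1}(D\eta)^TD\eta,\qquad\cA=\nabla I_\eta\delta,\qquad\cZ=G\,(z\cdot\nabla).
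\]
The transport term $\cZ$ is needed only in Section~\ref{s7}.

\begin{Lemma}\label{LZ}
We have $\langle\cZ W,W\rangle=-\frac12\langle(z\cdot\nabla G)W,W\rangle$. Moreover, $\cZ=S\Lambda$, where $\|S\|_{(r)}\les\sum_i|b_iG|_{r+c}$ and $b_i=z_i+x_i\dive z/(2a)$.
\end{Lemma}
\begin{proof}
The identity follows from $\dive(w^az)=0$. Let $Z_i=\partial_i-x_i\,x\cdot\nabla$. Since $w\dive z=2a\,x\cdot z$ and $\sum x_iZ_i=w\,x\cdot\nabla$, we have $z\cdot\nabla=\sum b_iZ_i$. A direct computation gives
\[
2Z_i=[x_i,L_a]+(n+1+2a)x_i .
\]
The eigenvalues of $L_a$ on adjacent levels differ by $O(N)$. Hence $Z_i\Lambda^{-1}$ is bounded and has bandwidth one. We take $S=\sum b_iGZ_i\Lambda^{-1}$ and use \eqref{mult}.
\end{proof}

Let $\cB_0(t)$ and $\cB_1(t)$ be operators on $\cH$ which are continuous in $t$ for every norm $\|\cdot\|_{(r)}$. We consider the equations
\begin{align}
W_t+G^{-1}(\cA+\cZ)W&=\cB_0W+f,\label{P1}\\
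W_{tt}+G^{-1}\cA W&=\cB_0W+\cB_1W_t+f,\label{P2}
\end{align}
and we put
\[
M_r=1+\sup_t\big(\|G^{-1}\|_{(r)}+\|I_\eta\|_{(r)}+\|S\|_{(r)}+\|\cB_0\|_{(r)}+\|\cB_1\|_{(r)}\big).
\]

\begin{Proposition}\label{Plin}
For initial data in $\CC$ and $f\in C([0,T];\CC)$, the equation \eqref{P1} has a unique solution in $C^1([0,T];\CC)$, and \eqref{P2} has a unique solution in $C^2([0,T];\CC)$. For $k\ge2$,
\begin{equation}\label{tame}
\sup_t\|W\|_k\les D_k+M_{k+1}D_2 .
\end{equation}
For \eqref{P1}, $D_k=\|W(0)\|_k+\sup_t\|f\|_k$. For \eqref{P2}, $D_k=\|W(0)\|_{k+1}+\|W_t(0)\|_k+\sup_t\|f\|_k$, and the same bound holds for $\|W_t\|_k$. The constants depend only on $k,T,m,\cU$ and on a bound for $M_3+\sup_t(|\eta_t|_{r_0}+|z|_{r_0})$.
\end{Proposition}
\begin{proof}
Let $Q=\sum_{N\le N_0}\pi_N$. We replace $\cA$ and $\cZ$ by $Q\cA Q$ and $Q\cZ Q$. The equations become linear ordinary differential equations in the domain of each $\Lambda^k$, so they have solutions with values in $\CC$. The estimates below are independent of $N_0$, and they also hold for smooth solutions with $Q=1$. We write
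\[
W_k=\Lambda^kW,\qquad\phi=\delta QW,\qquad\phi_k=\Lambda^k\phi .
\]

\emph{The commutator.} By Lemma~\ref{Lcx},
\[
\Lambda^kG^{-1}Q(\cA+\cZ)QW=G^{-1}Q(\cA+\cZ)QW_k+R_k,
\]
where $R_0=0$ and
\begin{equation}\label{Rk}
R_k=[\Lambda^k,G^{-1}]Q(\cA+\cZ)QW+G^{-1}Q\big(\nabla[\Lambda^k,I_\eta]\phi+[\Lambda^k,S]\Lambda QW\big).
\end{equation}
Let $k\ge2$. From \eqref{grad} and \eqref{H1} we get $\|\Lambda\phi\|_X\les\|W\|_2$. Using \eqref{grad} and Lemma~\ref{Lcom} for $I_\eta\colon X\to Y$, we obtain
\begin{align*}
\|\cA QW\|_{k-1}&\les\|\Lambda^kI_\eta\phi\|_Y\les\|\phi_k\|_X+M_k\|W\|_2,\\
\|\nabla[\Lambda^k,I_\eta]\phi\|_0&\les\|\Lambda[\Lambda^k,I_\eta]\phi\|_Y\les\|\phi_k\|_X+M_{k+1}\|W\|_2 .
\end{align*}
In the same way, $\|(\cA+\cZ)QW\|_0\les\|W\|_2$ and
\[
\|\cZ QW\|_{k-1}+\|[\Lambda^k,S]\Lambda QW\|_0\les\|W\|_k+M_k\|W\|_2 .
\]
One more application of Lemma~\ref{Lcom}, to $[\Lambda^k,G^{-1}]$, gives
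\begin{equation}\label{Rest}
\|R_k\|_0\les\|\phi_k\|_X+\|W\|_k+M_{k+1}\|W\|_2 .
\end{equation}

\emph{The first order equation.} We apply $\Lambda^k$ and take the inner product with $GW_k$. With $e_k=\langle GW_k,W_k\rangle$, Lemma~\ref{LZ} gives
\begin{equation}\label{idn}
\begin{split}
\tfrac12e_k'+(I_\eta\phi_k,\phi_k)
={}&\tfrac12\langle G_tW_k,W_k\rangle+\tfrac12\langle(z\cdot\nabla G)QW_k,QW_k\rangle\\
&+\langle\Lambda^k(\cB_0W+f)-R_k,GW_k\rangle .
\end{split}
\end{equation}
The term $(I_\eta\phi_k,\phi_k)$ controls $\|\phi_k\|_X^2$. By \eqref{Rest}, Lemma~\ref{Lcom}, and Young's inequality,
\begin{equation}\label{gron}
e_k'\les e_k+M_{k+1}^2e_2+\|f\|_k^2 .
\end{equation}

\emph{The second order equation.} Here $\cZ=0$. We take the inner product with $G\partial_tW_k$ and use the energy
\[
e_k=\langle G\partial_tW_k,\partial_tW_k\rangle+(I_\eta\phi_k,\phi_k)+\|W_k\|_0^2 .
\]
The operator $I_\eta$ is symmetric, and $|((\partial_tI_\eta)\phi_k,\phi_k)|\les\|\phi_k\|_X^2$ by \eqref{bil}. Since $e_k$ controls $\|\phi_k\|_X^2$, the bound \eqref{Rest} again leads to \eqref{gron}. Also, $e_k(0)\les D_k^2$ by \eqref{grad} and \eqref{H1}.

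\emph{Conclusion.} We apply Gronwall's inequality to \eqref{gron}, first for $k=2$ and then for general $k$. This proves \eqref{tame}. The equation then bounds the highest time derivative, so the Arzel\`a--Ascoli theorem allows us to let $N_0\to\infty$ along a subsequence. For $k=0$ and $Q=1$ there is no commutator, and in both cases
\begin{equation}\label{base}
e_0'\les e_0+\|f\|_0^2 .
\end{equation}
This proves uniqueness.
\end{proof}

We now turn to the half-line. Let $m=m_*$, and let $\cU$ be a neighborhood of $\id$ on which $(I_\eta f,f)\ge\frac12\|f\|_X^2$ and $G\le2m_*^{-1}$. By \eqref{gap}, there is $\nu=\nu(n,s)>0$ such that
\begin{equation}\label{nu}
m_*^{-1}\|\PP W\|_0^2+\tfrac14\|\delta W\|_X^2\ge3\nu\langle GW,W\rangle .
\end{equation}

\begin{Proposition}\label{Pdecay}
Consider \eqref{P1} on $[0,\infty)$, and redefine
\begin{align*}
M_r&=1+\sup_te^{\nu t}\big(\|G^{-1}-m_*\|_{(r)}+\|I_\eta-I_{\id}\|_{(r)}+\|S\|_{(r)}+\|\cB_0+\PP\|_{(r)}\big),\\
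D_k&=\|W(0)\|_k+\sup_te^{\nu t}\|f\|_k .
\end{align*}
Assume that these quantities are finite. Then
\[
\sup_te^{\nu t}\|W\|_k\les D_k+M_{k+1}D_2,\qquad k\ge2,
\]
with constants that depend on a bound for $M_3+\sup_te^{\nu t}(|\eta_t|_{r_0}+|z|_{r_0})$.
\end{Proposition}
\begin{proof}
The solution exists by Proposition~\ref{Plin}, and we use \eqref{idn} with $Q=1$. The operators $m_*$, $I_{\id}$, and $\PP$ commute with $\Lambda$. Thus in \eqref{Rk} we may replace $G^{-1}$ and $I_\eta$ inside the commutators by $G^{-1}-m_*$ and $I_\eta-I_{\id}$. Consequently, \eqref{Rest} holds with an extra factor $e^{-\nu t}$. The first two terms on the right of \eqref{idn} carry the same factor, and
\[
\langle\Lambda^k\cB_0W,GW_k\rangle\le-m_*^{-1}\|\PP W_k\|_0^2+Ce^{-\nu t}\big(\|W\|_k+M_k\|W\|_0\big)\|W\|_k .
\]
We use $\frac14\|\phi_k\|_X^2$ to absorb the contribution of $\|\phi_k\|_X$ in \eqref{Rest}, and we bound the term with $f$ by $\nu e_k+C\|f\|_k^2$. By \eqref{nu},
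\[
e_k'+4\nu e_k\le Ce^{-\nu t}\big(e_k+M_{k+1}^2e_2\big)+CD_k^2e^{-2\nu t}.
\]
As $e^{-\nu t}$ is integrable, Gronwall's inequality gives the claim for $k=2$, and then for all $k$.
\end{proof}

\section{Concluding the proofs of Theorem~\ref{T1} and Theorem~\ref{T2}(i)}\label{s6}
We treat \eqref{L2} and indicate the changes for \eqref{L1}. We grade $C^j([0,T];\CC)$ by the norms $\sup_t\sum_{i\le j}|\partial_t^i\eta|_r$. This is a tame space. Indeed, the map $\eta\mapsto(\sum_{e^l\le N+1<e^{l+1}}\pi_N\eta)_{l\ge0}$ identifies it with a tame direct summand of the space of exponentially decreasing sequences in the Banach space $C^j([0,T];\cH)$.

\emph{Existence.} Let $\cU$ be the neighborhood of $\eta_0$ from Lemma~\ref{LN}. Choose $T_0$ so that
\[
\eta^{\rm app}=\eta_0+tv_0+\tfrac12t^2\cN(\eta_0)
\]
stays in $\cU$ on $[0,T_0]$. On the open set of $\eta\in C^2([0,T_0];\CC)$ with values in $\cU$, define
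\[
\cF(\eta)=\big(\eta_{tt}-\cN(\eta),\,\eta(0),\,\eta_t(0)\big)\in C([0,T_0];\CC)\times\CC\times\CC .
\]
The estimates of Lemma~\ref{LN} hold at each time, so $\cF$ is smooth tame.

In the equation $\xi_{tt}-\cN'(\eta)\xi=f$ we substitute $W=mA\xi$ and multiply by $mA$. Since $mAA^T=G^{-1}$, the formula \eqref{lin} turns it into \eqref{P2} with source $mAf$. Here $\cB_0$ and $\cB_1$ are multiplications by matrices which are smooth tame functions of $(\eta,\eta_t,\eta_{tt})$. By \eqref{mult} and \eqref{band}, near any given $\eta$ we have
\[
M_r\les1+\sup_t\big(|\eta|_{r+c}+|\eta_t|_{r+c}+|\eta_{tt}|_{r+c}\big).
\]
Proposition~\ref{Plin} shows that $\cF'(\eta)$ is bijective. Together with the equation, which gives $W_{tt}$, it shows that the inverse obeys tame bounds. By Theorem~\ref{NM}, the map $\cF$ has a smooth local inverse near $\cF(\eta^{\rm app})=(f^{\rm app},\eta_0,v_0)$.

We have $f^{\rm app}(0)=0$. Let $\chi$ be a continuous function which is $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Then $\chi(t/T)f^{\rm app}\to f^{\rm app}$ in $C([0,T_0];\CC)$ as $T\to0$. For small $T$, the function
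\[
\eta=\cF^{-1}\big(\chi(t/T)f^{\rm app},\eta_0,v_0\big)
\]
is therefore defined, and it solves \eqref{L2} on $[0,T]$. It is smooth in time by the equation. The same formula applies to nearby data and gives smooth dependence. To include $m$, we apply the argument to $(\eta,m)\mapsto(\cF(\eta),m)$, whose derivative is triangular.

\emph{Uniqueness.} Let $\eta$ and $\tilde\eta$ be smooth solutions with the same data. For a short time both take values in the convex set $\cU$. The difference $\xi=\tilde\eta-\eta$ solves $\xi_{tt}-\cN'(\eta)\xi=f$, where, by Taylor's formula and for some $r$,
\[
\|f\|_0\les\|\xi\|_r^2\le\|\xi\|_0\|\xi\|_{2r}\les\|\xi\|_0 .
\]
Thus \eqref{base} gives $\xi=0$ for a short time. The argument can be restarted at any time up to which the solutions agree, so they agree on their common interval.

For \eqref{L1} we use $\cF(\eta)=(\eta_t-\cN(\eta),\eta(0))$ on $C^1([0,T_0];\CC)$, the approximation $\eta^{\rm app}=\eta_0+t\cN(\eta_0)$, and the equation \eqref{P1} with $z=0$. Nothing else changes.\qed

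\section{Global solutions near the Barenblatt profile}\label{s7}
In this section we prove Theorem~\ref{T3}.

\emph{The profile.} The function $w$ is the sum of a constant and a radial element $w_2$ of $Y_2$. The operator $I_{\id}$ is positive, preserves the levels, and commutes with rotations. Hence $I_{\id}1$ is constant and $I_{\id}w_2=\lambda w_2$ with $\lambda>0$. For constant $m$ we get $\cN(\id)=2\lambda m\,\id$, so $m_*=1/(2\lambda)$.

\emph{Reduction to $m=m_*$.} We use Moser's method \cite{Mo}. The condition on the mass says that $(w(m-m_*),1)=0$. By Lemma~\ref{Lcx} and \eqref{H2}, the operator $\delta\nabla$ preserves $Y_N$ and is bounded below there, uniformly in $N\ge1$. Thus
\[
y=\nabla(\delta\nabla)^{-1}\big(w(m-m_*)\big)
\]
belongs to $\CC$ and depends continuously on $m$. It satisfies $\dive(w^ay)=-w^a(m-m_*)$, and it is tangent to $\partial B$ because $\delta y=0$ there. Let $m_\theta=m_*+\theta(m-m_*)$. The flow $\psi$ of $y/m_\theta$ from $\theta=0$ to $\theta=1$ pushes $\rho_*$ to $mw^a$. It is close to $\id$ in any given $C^r$ norm if $r_1$ is large and $\epsilon_1$ is small. After relabeling by $\psi$, we may assume that $m=m_*$.

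\emph{Self-similar variables.} We have $\cN(\ell\eta)=\ell^{2s-n-1}\cN(\eta)$ and $\ell'=\ell^{2s-n-1}$. Hence $\ell(t)\hat\eta(\tau)$, where $\tau=\log\ell(t)$, solves \eqref{L1} if and only if
\begin{equation}\label{ss}
\hat\eta_\tau=\cE(\hat\eta):=\cN(\hat\eta)-\hat\eta,\qquad\hat\eta(0)=\eta_0 .
\end{equation}
Every relabeling which preserves $\rho_*$ is a steady state of \eqref{ss}. We remove this degeneracy by a gauge term, in the manner of DeTurck \cite{DT}, and solve
\begin{equation}\label{gauge}
\eta_\tau=\cE(\eta)-D\eta\,z,\qquad z=\PP(\eta-\id),\qquad\eta(0)=\eta_0 .
\end{equation}
Since $\delta z=0$, the field $z$ is tangent to $\partial B$, and its flow $\varphi(\tau)$ preserves $\rho_*$. By \eqref{force}, we have $\cE(\eta\circ\varphi)=\cE(\eta)\circ\varphi$. Therefore $\hat\eta=\eta\circ\varphi$ solves \eqref{ss}, and $\hat\eta_\#\rho_*=\eta_\#\rho_*$.

\emph{Solution of \eqref{gauge}.} Let $\nu$ be as in \eqref{nu}. Denote by $C^j_\nu$ the space of $\xi\in C^j([0,\infty);\CC)$ for which all the norms $\sup_\tau e^{\nu\tau}\sum_{i\le j}|\partial_\tau^i\xi|_r$ are finite. It is tame, as in Section~\ref{s6}. For $\eta\in\id+C^1_\nu$ with values in $\cU$, let
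\[
\cF(\eta)=\big(\eta_\tau-\cE(\eta)+D\eta\,\PP(\eta-\id),\ \eta(0)\big).
\]
Since $\cE(\id)=0$, we may write $\cE(\eta)=\int_0^1\cE'(\id+\theta(\eta-\id))(\eta-\id)\,d\theta$. The derivatives of $\cF$ are multilinear in increments which decay like $e^{-\nu\tau}$. Hence Lemma~\ref{LN} shows that $\cF$ is a smooth tame map into $C^0_\nu\times\CC$.

By \eqref{lin}, we have $\cE'(\eta)\xi=A^T(D\cE(\eta))^T\xi-A^T\cA(m_*A\xi)$. In terms of $W=m_*A\xi$, the linearization of \eqref{gauge} is thus \eqref{P1}, with
\[
(\cB_0+\PP)W=\Big(AA^T(D\cE(\eta))^TD\eta-A\,D\eta_\tau-A\,(z\cdot\nabla D\eta)\Big)W-\PP\big(D(\eta-\id)W\big).
\]
All the coefficients on the right vanish when $\eta\equiv\id$, and so do $G^{-1}-m_*$, $\kappa_\eta-\kappa_{\id}$, and $b_iG$. By the mean value formula, \eqref{mult}, and \eqref{band}, the quantities $M_r$ in Proposition~\ref{Pdecay} satisfy, near any given $\eta$,
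\[
M_r\les1+\sup_\tau e^{\nu\tau}\big(|\eta-\id|_{r+c}+|\eta_\tau|_{r+c}\big).
\]
Propositions~\ref{Plin} and~\ref{Pdecay}, together with the equation for $W_\tau$, show that $\cF'(\eta)$ is bijective and that its inverse obeys tame bounds.

Since $\cF(\id)=(0,\id)$, Theorem~\ref{NM} provides a solution $\eta\in\id+C^1_\nu$ of \eqref{gauge} for every $\eta_0$ in a neighborhood of $\id$ in $\CC$. Such a neighborhood contains all smooth $\eta_0$ that are close enough to $\id$ in one $C^r(\bar B)$ norm. The solution is smooth in $\tau$ by the equation. Theorem~\ref{T3} follows with $\Psi(t)=\eta(\log\ell(t))$.\qed

\section{Weak-strong uniqueness}\label{s8}
We prove Theorem~\ref{T2}(ii) by the modulated energy method of \cite{Du,Se}. The field $\nabla g*\rho$ is not Lipschitz outside the support, so that method does not apply directly. We compensate with a nonnegative exterior potential, an idea used for stationary densities in \cite{RS}.

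Let $\rho$ be the density of a smooth solution on $[0,T]$, and let $P=g*\rho$. Since $|\nabla\rho|+|\rho_t|\les\dist^{-s}$, the bound \eqref{unif} shows that $P\in C^1([0,T]\times\R^n)$. By Lemma~\ref{LN}, the restriction of $P$ to $\Sigma=\{(t,x):x\in\bar\Omega(t)\}$ is smooth. From \eqref{varP} we get
\begin{equation}\label{EE}
\frac d{dt}E(\rho)=-\int\rho|\nabla P|^2 .
\end{equation}
In particular, $\rho$ is a weak solution.

\begin{Lemma}\label{Lext}
There is $q\in C_c^\infty([0,T]\times\R^n)$ with $q=P$ on $\Sigma$ such that $\zeta=P-q$ and $u=-\nabla q$ satisfy
\[
\zeta\ge0,\qquad|\zeta_t+u\cdot\nabla\zeta|\les\zeta .
\]
\end{Lemma}
\begin{proof}
First let $q$ be any compactly supported smooth extension of $P|_\Sigma$. Let $x=x_0+de$, where $x_0\in\partial\Omega(t)$, the vector $e$ is the outer unit normal at $x_0$, and $d>0$ is small. Then
\[
d^{1-s}\partial_e^2P(x)=\int\partial_e^2g(e-y)\,d^{s-1}\rho(x_0+dy)\,dy .
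\]
The function $d^{s-1}\rho(x_0+dy)$ is bounded by $C|y|^{1-s}$ and vanishes for $|y-e|<1$. As $d\to0$, it converges to $\beta(-y\cdot e)_+^{1-s}$, where $\beta=\beta(t,x_0)$ is positive and continuous. The dominated convergence theorem applies.

In the limit integral we may replace $\partial_e^2g$ by $\Delta g$, since tangential derivatives integrate to zero over the hyperplanes normal to $e$. We have $\Delta g=(n-2s)(2-2s)|x|^{-2}g>0$. By compactness, $\partial_e^2P\gtrsim d^{s-1}$ for small $d$, uniformly in $(t,x_0)$. Since $q$ is smooth, and $\zeta$ and $\nabla\zeta$ vanish at $x_0$, two integrations give
\begin{equation}\label{low}
\zeta\gtrsim d^{1+s}\quad\text{for small }d .
\end{equation}
We replace $q$ by $\chi q$, where $0\le\chi\le1$ equals $1$ near $\Sigma$ and is supported in the union of $\Sigma$ and the region where \eqref{low} holds. As $P>0$, the new $\zeta$ is positive everywhere outside $\Sigma$.

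Let $D_t=\partial_t+u\cdot\nabla$. From $\rho_t=-\dive(\rho u)$ we obtain
\[
D_tP(x)=\int(u(x)-u(y))\cdot\nabla g(x-y)\,\rho(y)\,dy .
\]
After the substitution $y=x-y'$ we may differentiate under the integral, and \eqref{unif} shows that $D_tP$ is $C^1$ in $x$ on $\R^n$. At exterior points near the boundary,
\[
|\nabla^2D_tP(x)|\les\int|x-y|^{2s-n-2}\rho(y)\,dy\les d^{s-1}.
\]
The function $D_t\zeta=D_tP-D_tq$ is $C^1$ in $x$ and vanishes on $\Sigma$. Hence $|D_t\zeta|\les d^{1+s}\les\zeta$ near $\Sigma$. On compact sets disjoint from $\Sigma$, the function $\zeta$ is bounded below. For large $|x|$ we have $\zeta=P$ and $|D_t\zeta|=|P_t|\les P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}(ii)]
Let $\sigma$ be a weak solution with $\sigma(0)=\rho_0$. Put $\omega=\sigma-\rho$ and $p=g*\sigma$. Since $\zeta\rho=0$,
\[
H(t):=E(\sigma)-E(\rho)-\int q\,\omega=\tfrac12\|\omega\|_{\dot H^{-s}}^2+\int\zeta\sigma .
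\]
We combine \eqref{EI} and \eqref{EE} with the equations for $\sigma$ and $\rho$, tested against $q$. For a.e. $t$, this gives
\[
H(t)\le\int_0^t\!\!\int\Big(-\sigma\nabla p\cdot(\nabla p+u)-q_t\,\omega\Big).
\]
Now
\[
-\nabla p\cdot(\nabla p+u)\le u\cdot(\nabla p+u)=u\cdot\nabla(g*\omega+\zeta),
\qquad
\int\rho u\cdot\nabla g*\omega=\int\rho_t\,g*\omega=\int P_t\,\omega .
\]
Since $\rho\zeta_t=0$, it follows that
\[
H(t)\le\int_0^t\!\!\int\Big(\omega\,u\cdot\nabla g*\omega+\sigma D_t\zeta\Big)\les\int_0^tH,
\]
where we used Lemmas~\ref{Lcomm} and~\ref{Lext}. The function $H$ is bounded, so Gronwall's inequality yields $H=0$ a.e. By weak continuity, $\sigma=\rho$ on $[0,T]$.
\end{proof}

\appendix
\section{Hardy inequalities, a commutator bound, and the inverse function theorem}\label{sA}

The first inequality below is \cite[Theorem~1.4.4.4]{Gr}, with the exponent $s/2<1/2$. The second is the weighted embedding from \cite{KMP} used in \cite[Lemma~A.1]{Li}, for one derivative and the power $1-s$ of the distance.

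\begin{Lemma}[Hardy inequalities]
For $0<s<1$ and $\phi\in\CC$,
\begin{align}
\int_Bw^{-s}\phi^2&\les\|\phi\|^2_{H^{s/2}(B)},\label{A1}\\
\|\phi\|^2_{H^{(1+s)/2}(B)}&\les\int_Bw^{1-s}\big(|\nabla\phi|^2+\phi^2\big).\label{A2}
\end{align}
\end{Lemma}

The next estimate is the basic one in \cite{Du,Se}. We include a short proof.

\begin{Lemma}\label{Lcomm}
Let $u\in C_c^\infty(\R^n)$, and let $\omega\in L^1\cap L^\infty$ satisfy $\nabla g*\omega\in L^2_{\rm loc}$. Then
\[
\Big|\int\omega\,u\cdot\nabla g*\omega\Big|\les\|\nabla u\|_{L^\infty}\|\omega\|^2_{\dot H^{-s}} .
\]
\end{Lemma}
\begin{proof}
By mollification we may assume that $\phi=g*\omega$ is smooth. Since $\omega=(-\Delta)^s\phi$, the integral is a constant multiple of
\[
\iint|x-y|^{-n-2s}\big(u(x)\cdot\nabla_x+u(y)\cdot\nabla_y\big)(\phi(x)-\phi(y))^2\,dx\,dy .
\]
We integrate by parts on $\{|x-y|>\epsilon\}$. The boundary term is $O(\epsilon^{2-2s})$, and the remaining integral is bounded by $C\|\nabla u\|_{L^\infty}\|\phi\|_{\dot H^s}^2$.
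\end{proof}

We use the terminology of Hamilton \cite{H}. A map $\cF$ between graded Fr\'echet spaces \emph{obeys tame bounds} if, near each point, $|\cF(f)|_r\le C_r(1+|f|_{r+c})$ for all large $r$. It is \emph{tame} if it is also continuous, and \emph{smooth tame} if it is smooth and all its derivatives are tame. A \emph{tame space} is a tame direct summand of a space of exponentially decreasing sequences in a Banach space.

\begin{Theorem}[Nash--Moser; {\cite[Theorems II.3.1.1 and III.1.1.1]{H}}]\label{NM}
Let $\cF$ be a smooth tame map from an open subset of a tame space to a tame space. Suppose that $\cF'(f)$ is bijective for every $f$ and that $(f,h)\mapsto\cF'(f)^{-1}h$ is tame. Then $\cF$ is locally invertible, and its local inverses are smooth tame.
\end{Theorem}

It suffices to check tame bounds for the inverse. Its continuity then follows from the identity
\[
\cF'(f)^{-1}-\cF'(f_0)^{-1}=\cF'(f)^{-1}\big(\cF'(f_0)-\cF'(f)\big)\cF'(f_0)^{-1}.
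\]

\end{document}
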